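\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\La}{\Lambda}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Dense sublattices of a random lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit law, as $n\to\infty$, of the smallest covolume of a rank $k$ sublattice of a random lattice in $\R^n$, uniformly in $0<k<n$. Although the number of sublattices of bounded covolume has infinite variance for $2\le k\le n-2$, the normalized covolumes converge to a Poisson process, and different ranks become independent. The intensity differs from the one given by the mean value formula by the measure of the semistable locus in dimension $\min(k,n-k)$. We also improve Thunder's lower bound for Rankin's constant.
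\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Our results}
Let $\La\subset\R^n$ be a lattice of covolume $1$, chosen according to the $\SL_n(\R)$-invariant probability measure. For $0<k<n$ let $\Gr_k(\La)$ be the set of its primitive sublattices of rank $k$. Write $|L|$ for the covolume of a lattice $L$ in its span, and put
\[
d_k(\La):=\min_{L\in\Gr_k(\La)}|L|.
\]
The square of $d_k(\La)$ is the $k$-th Rankin invariant of $\La$ \cite{rankin}. Its supremum $\gamma_{n,k}$ over all lattices of covolume $1$ is Rankin's constant.

The law in large dimension of $d_1$, the length of a shortest vector, has been known since the work of Rogers \cite{rogers}. We determine the law of $d_k$ for every $k$.

The right normalization comes from a mean value formula. Let $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$. Put $\xi_1=1$, $\xi_m=\xi(m)$ for $m\ge2$, and $\Xi_m=\xi_1\cdots\xi_m$. Define
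\[
c_{n,k}:=\frac{\Xi_k\,\Xi_{n-k}}{n\,\Xi_n},\qquad V(L):=c_{n,k}|L|^n\quad\text{for $L$ of rank $k$}.
\]
Thunder \cite{thunder} proved that
\begin{equation}\label{eq:thunder}
\E\,\#\{L\in\Gr_k(\La)\mid V(L)\le x\}=x ;
\end{equation}
see also \cite{kim}, Theorem 3. On the other hand, Kim \cite{kim} showed that the second moment of this count is infinite for $2\le k\le n-2$. The method of moments, which settles the case $k=1$, is therefore unavailable.

A lattice $L$ of rank $k$ is \emph{semistable} if $|A|\ge|L|^{i/k}$ for all its sublattices $A$, where $i$ is the rank of $A$. Let $X_k$ be the space of lattices of rank $k$ up to similarity, $\mu_k$ its Haar probability measure, and $X_k^{\sst}$ the semistable locus. We call the class $[L]\in X_k$ the shape of $L$. Put
\[
\theta_k:=\mu_k(X_k^{\sst}),\qquad \bar k:=\min(k,n-k).
\]
One has $\theta_1=1$, $0<\theta_k<1$ for $k\ge2$, and $\theta_k\to1$. Here is our main result.

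\begin{theo}\label{thm:main}
Fix $r\ge1$. For each large $n$ let $k_1,\dots,k_r$ be distinct integers in $[1,n-1]$, depending on $n$ in any way. As $n\to\infty$, the point processes
\[
\big(\theta_{\bar k_j}V(L)\big)_{L\in\Gr_{k_j}(\La)},\qquad j=1,\dots,r,
\]
converge jointly in law to independent Poisson processes of intensity $1$ on $[0,\infty)$. In particular
\[
\sup_{0<k<n}\ \sup_{x\ge0}\ \Big|\PP\big(c_{n,k}\,d_k(\La)^n>x\big)-e^{-\theta_{\bar k}x}\Big|\longrightarrow0.
\]
\end{theo}

The factor $\theta_{\bar k}$ is explained by the shapes of the dense sublattices.

\begin{theo}\label{thm:shape}
Fix $k$. As $n\to\infty$, the point process $(V(L),[L])_{L\in\Gr_k(\La)}$ converges in law to the Poisson process of intensity $dx\otimes\mu_k|_{X_k^{\sst}}$. The law of the shape of a densest sublattice of rank $k$ converges to $\mu_k$ conditioned on $X_k^{\sst}$.
\end{theo}

Theorem \ref{thm:main} concerns boundedly many ranks at a time. For all ranks at once we have the following.

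\begin{theo}\label{thm:all}
With probability $1-O(n^{-1/12})$,
\[
n^{-2/n}\le c_{n,k}^{1/n}\,d_k(\La)\le n^{2/n}\qquad\text{for all }0<k<n.
\]
\end{theo}

Formula \eqref{eq:thunder} gives Thunder's bound $c_{n,k}\gamma_{n,k}^{n/2}\ge1$, and by Theorem \ref{thm:main} a typical lattice does no better, up to a bounded factor. Our last result gains a factor of order $n^2$ in every rank.

\begin{theo}\label{thm:rankin}
For all $0<k<n$ we have $c_{n,k}\,\gamma_{n,k}^{n/2}\ge n(n-\bar k)/(4e)$.
\end{theo}

\subsection{On the proofs}
There are two difficulties. The first is that the moments are dominated by lattices far out in the cusp. We deal with it by a truncation, in the spirit of Arthur's \cite{arthur}. A sublattice $L$ is counted only if it contains no $A$ with $V(A)$ abnormally small. The thresholds are those of the ambient dimension $n$. When $k$ is fixed and $n\to\infty$, the region that they cut out in $X_k$ tends to $X_k^{\sst}$. In Section \ref{sec:rel} we bound the variance of the truncated count, uniformly in $k$, and we show that two dense sublattices are placed almost like independent random subspaces. Complementary ranks need a separate computation.

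The second difficulty is that for $k$ proportional to $n$, a bounded number of sublattices already span $\R^n$. Their configurations then have moduli, and we have no formula for the higher moments. We use a symmetry instead. Dilate the span of one dense sublattice $L$ and contract its orthogonal complement. This is the geodesic action of Borel and Serre \cite{borelSerre}. It multiplies $V(L)$ by any given constant and hardly changes $V(L')$ for the other dense sublattices $L'$. So the law of the other sublattices, as seen from $L$, is almost independent of $V(L)$. Averaging $V(L)$ over a long interval and using the variance bound, we find that this law is the unconditioned one. That property characterizes the Poisson process \cite{mecke}. The argument is given in Section \ref{sec:limit}.

The general idea of recognizing a Poisson process by its invariance under a perturbation is not new; see Liggett \cite{liggett} and Biskup--Louidor \cite{biskup}.

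\subsection{Example: the densest plane}
For $k=2$ the semistable locus is the part $\operatorname{Im}z\le1$ of the standard fundamental domain in the upper half plane. Hence $\theta_2=1-3/\pi\approx0.045$, and the limit law of $c_{n,2}d_2^n$ is exponential with mean about $22$, where \eqref{eq:thunder} would suggest mean $1$. The reason is that a plane with $V(L)\asymp1$ and a given unstable shape contains a vector shorter than the typical minimum by a constant factor. Such planes make up most of the mean \eqref{eq:thunder}, but they occur only in exponentially rare lattices. Proposition \ref{prop:pairs} also shows that, with probability tending to $1$, the densest plane contains no shortest vector of $\La$.

\subsection{Comparison with previous works}
For $r=1$ and $k_1=1$, Theorem \ref{thm:main} is due to Rogers \cite{rogers} and S\"odergren \cite{sodergren}. The independence of the ranks $1$ and $n-1$ is a theorem of Str\"ombergsson and S\"odergren \cite{strSod}.

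For other ranks, Shapira and Weiss \cite{shapiraWeiss} deduced from \eqref{eq:thunder} lower bounds for $d_k$ that hold with high probability, and proved that $\theta_k\to1$. Kim \cite{kim} computed the mean number of tuples of independent sublattices of total rank less than $n$. He also found the divergence mentioned above, and left open whether a restricted count of pairs could give statistical information. The prediction for $d_k$ suggested by the mean value formula is used as a heuristic by Ducas and Loyer \cite{ducasLoyer} in the analysis of lattice reduction. Theorem \ref{thm:all} justifies it in large dimension, up to a factor $1+O(\log n/n)$.

The closest work is the recent paper of Laarhoven \cite{laarhoven} on enumeration algorithms. For $k$ proportional to $n$ he finds sublattices whose covolume has the optimal exponent to leading order, for instance $n^{n/8+o(n)}$ in half rank. He too counts sublattices subject to an internal cutoff. Theorem \ref{thm:main} locates $d_k$ within a factor $1+O(1/n)$ and gives the law of the fluctuations at that scale. We know of no earlier limit law for any rank $2\le k\le n-2$.

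For $k=1$, the gain of order $n^2$ in Theorem \ref{thm:rankin} is Klartag's theorem on sphere packings \cite{klartag}. Our proof, in Section \ref{sec:rankin}, adapts his stochastic process to sublattices of any rank.

\section{The constants}\label{sec:const}

In Sections \ref{sec:const}--\ref{sec:limit} the dimension $n$ is sufficiently large. Implied constants are absolute unless we say otherwise.

\subsection{The function $D$}
Put $H_k=c_{n,k}^{-1/n}$, so that $|L|=H_kV(L)^{1/n}$. For $m\ge1$ let $\eta(m)=\log(\xi_{m+1}/\xi_m)$. By Stirling's formula $\eta(m)=\frac12\log m+O(1)$. For $a,b\ge1$ put
\[
D(a,b):=\log\frac{\Xi_{a+b}}{\Xi_a\Xi_b}=\sum_{p=1}^a\sum_{q=1}^b\eta(p+q-1).
\]
Since $\max(p,q)\le p+q-1\le a+b$, we have
\begin{equation}\label{eq:D}
D(a,b)=\frac{ab}{2}\big(\log(a+b)+O(1)\big).
\end{equation}
As $c_{a+b,a}=e^{-D(a,b)}/(a+b)$, it follows that
\begin{equation}\label{eq:H}
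0\le\log H_k=\frac{k(n-k)}{2n}\big(\log n+O(1)\big),\qquad \sum_{0<i<m}c_{m,i}\ll e^{-2m}.
\end{equation}
For fixed $k$ the definition gives $n\log H_k=k\log\xi_n+O_k(\log n)$. Hence
\begin{equation}\label{eq:fixed}
H_i\,H_k^{-i/k}\longrightarrow1\qquad(i,k\text{ fixed},\ n\to\infty).
\end{equation}

\subsection{The constants $\alpha$ and $\beta$}
For $0<i<l<n$ put
\[
\alpha(i,l):=c_{l,i}\,H_i^{\,l}H_l^{-i},\qquad \beta(i,l):=c_{n-i,l-i}\,H_l^{\,n-i}H_i^{-(n-l)}.
\]
The first will count dense sublattices of rank $i$ inside a given one of rank $l$. The second will count those of rank $l$ containing a given one of rank $i$.

\begin{lem}\label{lem:const}
If $1\le i<l\le n-i$, then $\beta(i,l)\ll n^{-1/6}$. If $1\le i<l\le n/2$, then $\alpha(i,l)\ll e^{-2l}$.
\end{lem}

\begin{proof}
Put $a=i$, $b=l-i$, $c=n-l$. In both cases $a\le c$. Let
\[
T=\sum_{p=1}^a\sum_{q=1}^c\eta(b+p+q-1)\le\frac{ac}2\big(\log n+O(1)\big).
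\]
Then $D(a,b+c)=D(a,b)+T$ and $D(a+b,c)=D(b,c)+T$. Substituting in the definitions gives
\[
l\,\alpha(i,l)=(n-i)\,\beta(i,l)=n^{b/n}e^{R/n},\qquad R=bT-cD(a,b)-aD(b,c).
\]
Since $b+c\ge n/2$, the estimate \eqref{eq:D} gives $R\le\frac12abc\log(C/l)$ for an absolute constant $C$. Since $\max(b,c)\ge n/3$, we have
\[
\tfrac13\,a\min(b,c)\le abc/n\le l^2.
\]
So $e^{R/n}$ is bounded for $l\le C$, and it is at most $(C/l)^{a\min(b,c)/6}$ for $l>C$. In all cases $e^{R/n}\ll l^{-1/6}$. If $l\le n/2$, then $a\min(b,c)=ab\ge l-1$, and $e^{R/n}\ll e^{-2l}$. Finally $n^{b/n}=b^{b/n}(n/b)^{b/n}\le el$. Thus $\beta(i,l)\ll l^{5/6}/n$ and $\alpha(i,l)\ll e^{R/n}$.
\end{proof}

\section{Absolute theory}\label{sec:abs}

This section describes a random lattice together with one marked sublattice.

\subsection{Generalities}
For $L\in\Gr_k(\La)$ let $P_L$ be the orthogonal projection onto the span of $L$. We identify $\La/L$ with $(1-P_L)\La$. We give $X_k$ the distance $\inf\log(\|g\|\,\|g^{-1}\|)$, where $g$ runs over the linear isomorphisms taking one lattice onto the other.

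Two sublattices $L,L'$ of ranks $k,l$ are called \emph{correlated} if
\[
\big|\tr(P_LP_{L'})-kl/n\big|>n^{-1/4}\min(\bar k,\bar l).
\]
We use the same word for their spans.

The dual $\La^*$ has the same law as $\La$. The map $L\mapsto L^\perp\cap\La^*$ is a bijection $\Gr_k(\La)\to\Gr_{n-k}(\La^*)$. It preserves $V$ and the property of being correlated. We refer to this as duality.

\begin{lem}\label{lem:angle}
Let $k\le l\le n-k$. A uniformly random $l$-plane is correlated with a given $k$-plane with probability $O(n^{-2})$.
\end{lem}

\begin{proof}
Let $P,P'$ be orthogonal projections of ranks $k,l$. The function $g\mapsto\tr(PgP'g^{-1})=\|PgP'\|_{HS}^2$ on $\mathrm{SO}(n)$ has mean $kl/n$ and is $2\sqrt k$-Lipschitz for the Hilbert--Schmidt distance. A $\lambda$-Lipschitz function on $\mathrm{SO}(n)$ deviates from its mean by more than $u$ with probability at most $2\exp(-c_0nu^2/\lambda^2)$, where $c_0>0$ is absolute (\cite{meckes}, Theorem 5.17). Take $u=kn^{-1/4}$.
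\end{proof}

\subsection{Unfolding}
Let $L\subset\R^a$ and $Q\subset\R^b$ be lattices of full rank, and let $\phi\in\Hom(Q,\R^a/L)$. Then
\[
\La=\{(u,v)\in\R^a\times Q\mid u\in\phi(v)\}
\]
is a lattice in which $L$ is primitive, and $\La/L=Q$. We call $\La$ a \emph{random extension} of $L$ if $Q$ is Haar random of prescribed covolume and, given $Q$, the homomorphism $\phi$ is uniformly distributed.

For $x>0$ let $\PP_{k,x}$ be the law of the following pair $(\La,L)$. The lattice $L\subset\R^k$ is Haar random with $V(L)=x$, and $\La$ is a random extension of $L$ of rank $n$ and covolume $1$. For every non-negative Borel function $F$ of the isometry class of the pair,
\begin{equation}\label{eq:unfold}
\E\sum_{L\in\Gr_k(\La)}F(\La,L)=\int_0^\infty\E_{k,x}F\,dx.
\end{equation}
This is the usual unfolding of a pseudo-Eisenstein series. The left side is an integral over $\SL_n(\R)/P(\Z)$, where $P$ is the stabilizer of $\R^k$. The Iwasawa decomposition disintegrates it into the measures $\PP_{k,x}$, and \eqref{eq:thunder} identifies the measure in $x$.

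By \eqref{eq:thunder} and scaling, a Haar random lattice $Q$ of rank $b$ and prescribed covolume satisfies
\begin{equation}\label{eq:mean}
\E\,\#\{C\in\Gr_j(Q)\mid |C|\le h\}=c_{b,j}\,h^b\,|Q|^{-j}\qquad(0<j<b).
\end{equation}
The function $V$ will always refer to the ambient dimension $n$. So for $0<i<k$
\begin{equation}\label{eq:inside}
\E_{k,x}\,\#\{A\in\Gr_i(L)\mid V(A)\le y\}=\alpha(i,k)\,x^{-i/n}y^{k/n}.
\end{equation}

\subsection{Semistable lattices}

\begin{lem}\label{lem:theta}
We have $1-\theta_m\ll e^{-2m}$ and $\inf_m\theta_m>0$.
\end{lem}

\begin{proof}
As in \cite{shapiraWeiss}, formula \eqref{eq:mean} gives $1-\theta_m\le\sum_ic_{m,i}$, and \eqref{eq:H} applies. It remains to see that each $\theta_m$ is positive. Consider the root lattice of vectors of sum zero in $\Z^{m+1}$. Its squared covolume is $m+1$. A basis of a sublattice $A$ of rank $i$ forms an $i\times(m+1)$ matrix whose columns have sum zero. So each column of a non-zero maximal minor can be exchanged for some other column, and there are at least $i+1$ non-zero maximal minors. Hence $|A|^2\ge i+1>(m+1)^{i/m}$ for $0<i<m$. These strict inequalities show that a neighbourhood of the root lattice is semistable.
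\end{proof}

\subsection{The geodesic action}\label{ssec:geod}
Let $L\in\Gr_k(\La)$ with $k\le n/2$. For $s\in\R$ let $a_s\in\SL_n(\R)$ act by $e^{s/(nk)}$ on the span of $L$ and by $e^{-s/(n(n-k))}$ on its orthogonal complement. The map $(\La,L)\mapsto(a_s\La,a_sL)$ preserves $[L]$ and carries $\PP_{k,x}$ to $\PP_{k,e^sx}$.

\begin{lem}\label{lem:geod}
Let $L'\in\Gr_l(\La)$. The distance between $[L']$ and $[a_sL']$ is at most $2|s|/n$. If $L'$ is not correlated with $L$, then
\[
\big|\log V(a_sL')-\log V(L')\big|\le2|s|\,n^{-1/4}+s^2/n.
\]
\end{lem}

\begin{proof}
Put $\lambda=1/(k(n-k))\le2/(nk)$. Then $\|a_s\|\,\|a_s^{-1}\|=e^{|s|\lambda}$, which gives the first claim. Let $\sigma_1,\dots,\sigma_l\in[0,1]$ be the eigenvalues of $P_{L'}P_LP_{L'}$ on the span of $L'$. At most $k$ of them are non-zero, and
\[
\log V(a_sL')-\log V(L')=-\frac{sl}{n-k}+\frac n2\sum_{p=1}^l\log\big(1-\sigma_p+\sigma_pe^{2s\lambda}\big).
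\]
The derivative at $s=0$ is $n\lambda(\tr(P_LP_{L'})-kl/n)$, which is at most $2n^{-1/4}$ in absolute value. The second derivative lies everywhere between $0$ and $nk\lambda^2/2\le2/n$.
\end{proof}

\section{Relative theory}\label{sec:rel}

We now fix one sublattice and count the others according to their position relative to it. Throughout,
\[
\delta:=n^{-1/12}.
\]

\subsection{Transversal sublattices}
Let $\La$ be a random extension of a fixed lattice $L$ of rank $a$, with quotient $Q$ of rank $b$. Put $m=a+b$ and let $0<j\le b$. The computation below is the classical one for a constant term of an Eisenstein series.

Suppose that $L'\in\Gr_j(\La)$ and $L'\cap L=0$. The image of $L'$ in $Q$ has finite index in a unique $C\in\Gr_j(Q)$. The span of $L'$ is the graph of a linear map $X:C\otimes\R\to\R^a$, which we view as an $a\times j$ matrix in orthonormal bases. If $\phi_0$ is a linear lift of $\phi|_C$, the maps that occur are exactly $X=\phi_0+\tau$ with $\tau\in\Hom(C,L\otimes\Q)$. The image of $L'$ is then $\tau^{-1}(L)$. Writing $q(\tau)$ for its index in $C$, we get
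\[
|L'|=q(\tau)\,|C|\,J(X),\qquad J(X):=\det(1+X^tX)^{1/2}.
\]

Let $w(q)$ be the number of classes $\tau$ modulo $\Hom(C,L)$ with $q(\tau)=q$. The lattice $\Hom(C,L)$ has covolume $|L|^j|C|^{-a}$, and $\phi_0$ is uniform modulo this lattice. Let $\mathcal E$ be a Borel set of matrices defined by conditions on the singular values. The mean over $\phi$ of the number of $L'$ with $|L'|\le h$ and $X\in\mathcal E$ is therefore
\begin{equation}\label{eq:glue}
|L|^{-j}\sum_{C\in\Gr_j(Q)}|C|^a\int_{\mathcal E}\ \sum_{q\le h/(|C|J(X))}w(q)\ dX.
\end{equation}

The series $\zeta_j(s)=\prod_{p=0}^{j-1}\zeta(s-p)$ counts the subgroups of $\Z^j$ by their index. A subgroup of $C$ of index $q$ is mapped into $L$ by exactly $q^a$ classes $\tau$. Counting the pairs formed by a subgroup and such a class gives
\begin{equation}\label{eq:dirichlet}
\zeta_j(s)\sum_qw(q)q^{-s}=\zeta_j(s-a)\qquad(s>a+j).
\end{equation}
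We also need the matrix beta integral (\cite{gupta}, Chapter 4)
\[
I(s):=\int J(X)^{-s}\,dX=\pi^{aj/2}\prod_{p=0}^{j-1}\frac{\Gamma((s-a-p)/2)}{\Gamma((s-p)/2)}\qquad(s>a+j-1).
\]
Together they give
\begin{equation}\label{eq:intertw}
I(s)\sum_qw(q)q^{-s}=\prod_{p=0}^{j-1}\frac{\xi(s-a-p)}{\xi(s-p)}.
\end{equation}

The next lemma is a conditional form of Kim's formula for independent pairs (\cite{kim}, Theorem 3).

\begin{lem}\label{lem:transv}
Suppose $j<b$. Then
\[
\E\,\#\{L'\in\Gr_j(\La)\mid L'\cap L=0,\ |L'|\le h\}=c_{m,j}\,h^m|\La|^{-j}.
\]
More generally, let $F$ be a non-negative Borel function on lattices of rank $j$ in $\R^m$. The mean of $\sum_{L'\cap L=0}F(L')$ equals the mean of $\sum_{L'\in\Gr_j(\La')}F(L')$, where $\La'\subset\R^m$ is Haar random of covolume $|\La|$.
\end{lem}

\begin{proof}
Average \eqref{eq:glue} over $Q$ by means of \eqref{eq:mean}, and use \eqref{eq:intertw} at $s=m$. The result is
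\[
|\La|^{-j}\,\frac{b\,c_{b,j}}{m}\,h^m\,I(m)\sum_qw(q)q^{-m}
=|\La|^{-j}h^m\,\frac{\Xi_j\Xi_{b-j}}{m\,\Xi_b}\cdot\frac{\Xi_b\,\Xi_{m-j}}{\Xi_{b-j}\,\Xi_m}.
\]
This is the first claim.

The subgroup of $\SL_m(\R)$ fixing $\R^a$ pointwise preserves the law of $\La$. As $j<b$, it acts transitively on the $j$-tuples of vectors that are independent modulo $\R^a$. The mean counting measure of the bases of the lattices $L'$ is an invariant measure on this set, and it is locally finite by the first claim. So it is a multiple of Lebesgue measure. The same holds for $\La'$. The two multiples agree by the first claim and \eqref{eq:mean}.
\end{proof}

\subsection{Complementary ranks}
When $j=b$ there is no average over $C$, and the sum over $q$ in \eqref{eq:glue} has to be estimated directly.

\begin{lem}\label{lem:compl}
Let $k\le l$, $k+l=n$ and $M\ge1$. Let $\La$ be a random extension, of rank $n$ and covolume $1$, of a fixed lattice $L$ of rank $k$. Consider the $L'\in\Gr_l(\La)$ with $L'\cap L=0$ and $V(L')\le M$.
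\begin{enumerate}
\item The mean number of those correlated with $L$ is $O(M/n)$.
\item If $k=l$ and $V(L)\ge\delta$, their mean total number is at most $(1+O(2^{-k}))M$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $G(s)=\zeta(s+1)\cdots\zeta(s+l-1)=\sum_dg(d)d^{-s}$. Then $g\ge0$ and $1\le G(1)\le G(1/2)\ll1$. By \eqref{eq:dirichlet}, $w(q)$ is at most the $q$-th coefficient of $\zeta_l(s-k)$, which is $q^{n-1}\sum_{d\mid q}g(d)$. Hence for $y>0$
\[
\sum_{q\le y}w(q)\le\sum_{d\le y}g(d)\Big(\frac{y^n}{nd}+y^{n-1}\Big)\le\frac{G(1)}{n}\,y^n\Big(1+O\big(n\min(1,y^{-1/2})\big)\Big).
\]
Taking residues at $s=n$ in \eqref{eq:intertw} gives $G(1)I(n)=n\,c_{n,l}\,\zeta_l(n)$. Note that $\zeta_l(n)=\zeta(k+1)\cdots\zeta(n)=1+O(2^{-k})$.

In \eqref{eq:glue} we have $C=Q$, $|C|=|L|^{-1}$ and $h=H_lM^{1/n}$. So \eqref{eq:glue} is at most
\[
\zeta_l(n)\,M\int_{\mathcal E}\Big(1+O\big(n\min(1,y(X)^{-1/2})\big)\Big)\frac{J(X)^{-n}\,dX}{I(n)},\qquad y(X)=\frac{h|L|}{J(X)}.
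\]
The measure $J(X)^{-n}dX/I(n)$ is the uniform probability measure on $l$-planes, written in the chart of graphs. Part (1) now follows from Lemma \ref{lem:angle}.

In part (2) the integral of the error term is $O\big(n(h|L|)^{-1/2}I(n-\frac12)/I(n)\big)$. Since $\Gamma(u)/\Gamma(u-\frac14)\asymp u^{1/4}$ for $u\ge\frac12$, we have
\[
I(n-\tfrac12)/I(n)\le e^{O(n)}\binom nk^{1/4}\le e^{O(n)}.
\]
On the other hand $(h|L|)^{1/2}\gg H_{n/2}\ge n^{n/8}e^{-O(n)}$ by \eqref{eq:H}. So the error is $O(2^{-k})$.
\end{proof}

\subsection{Truncation}
Let $k\le n/2$. We say that $L\in\Gr_k(\La)$ is \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item[-] $V(A)\ge\delta$ for every non-zero primitive sublattice $A$ of $L$, including $A=L$.
\item[-] $\La/L$ is semistable.
\end{itemize}
Under $\PP_{k,x}$ the second condition is independent of $L$ and has probability $\theta_{n-k}=1-O(e^{-n})$.

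\begin{lem}\label{lem:adm}
The following hold uniformly in $k\le n/2$.
\begin{enumerate}
\item For $x\ge\delta$ we have $\PP_{k,x}(L\text{ is not admissible})\ll e^{-k}$.
\item Uniformly in $\delta\le x\le n^2$, the events ``$L$ is admissible'' and ``$L$ is semistable'' differ by a set of $\PP_{k,x}$-measure $o(1)$.
\item For fixed $M$, with probability $1-o(1)$, every $L\in\Gr_k(\La)$ with $V(L)\le M$ is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:inside} and Lemma \ref{lem:const}, for $x\ge\delta$ the first condition fails with probability at most $\sum_{0<i<k}\alpha(i,k)\ll ke^{-2k}$. This proves (1).

By (1) and Lemma \ref{lem:theta}, both events in (2) have probability $1-O(e^{-k})$. So it suffices to treat a fixed $k$. For $A$ of rank $i<k$, the inequality $V(A)\ge\delta$ reads
\[
|A|\,|L|^{-i/k}\ge\rho_i,\qquad\rho_i:=H_i\delta^{1/n}(H_kx^{1/n})^{-i/k}.
\]
By \eqref{eq:fixed}, $\rho_i\to1$ uniformly in $x$. By \eqref{eq:mean}, the probability that some $|A|\,|L|^{-i/k}$ lies between $\rho_i$ and $1$ is at most $\sum_ic_{k,i}|1-\rho_i^k|=o(1)$. This proves (2).

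We bound the probability of failure in (3) in two ways. Formula \eqref{eq:thunder} in the ranks $1,\dots,k$, together with \eqref{eq:unfold} for the second condition, gives $k\delta+O(Me^{-n})$. Part (1) and \eqref{eq:unfold} give $\delta+O(Me^{-k})$. Use the first bound if $k\le\log n$ and the second otherwise.
\end{proof}

\subsection{Pairs of sublattices}
The second moment diverges because of the pairs that intersect. After truncation these pairs are negligible.

\begin{lem}\label{lem:overlap}
Let $k\le l\le n-k$ and $1\le M\le n^2$. Consider the pairs $(L,L')\in\Gr_k(\La)\times\Gr_l(\La)$ with $L$ admissible and $V(L),V(L')\le M$.
\begin{enumerate}
\item The mean number of those with $0\ne L\cap L'\ne L$ is $O(\delta e^{-k}M^2)$.
\item The mean number of those with $L\subsetneq L'$ is $O(\delta M^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
We work under $\PP_{k,x}$ with $\delta\le x\le M$, and condition on $L$. Let $A\subset L$ be primitive of rank $i$, where $1\le i\le k$ and $i<l$. Then $\La/A$ is a random extension of $L/A$ of covolume $|A|^{-1}$. The $L'$ with $L'\cap L=A$ correspond to the elements of $\Gr_{l-i}(\La/A)$ that meet $L/A$ trivially. As $l-i<n-k$, Lemma \ref{lem:transv} applies, with $h=H_lM^{1/n}/|A|$. It shows that the mean number of these $L'$ with $V(L')\le M$ is
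\begin{equation}\label{eq:above}
\beta(i,l)\,M^{1-i/n}\,V(A)^{-(n-l)/n}\ll\delta^2M\,V(A)^{-(n-l)/n}.
\end{equation}
The last step uses Lemma \ref{lem:const}. For $A=L$ the bound is $O(\delta M)$, and integration over $x$ gives (2).

Now let $i<k$. Suppose that $\mathcal I\subset[\delta,\infty)$ is an interval containing $V(L\cap L')$ for all the pairs under consideration whose intersection has rank $i$. We sum \eqref{eq:above} over the $A$ with $V(A)\in\mathcal I$, average over $L$ by \eqref{eq:inside}, and integrate over $x$. The mean number of these pairs is then
\[
\ll\delta^2M^2\,\alpha(i,k)\,U,\qquad U:=\frac kn\int_{\mathcal I}y^{-(n-k-l)/n}\,\frac{dy}{y}.
\]

If $k+l<n$, take $\mathcal I=[\delta,\infty)$. This gives $U\le k/\delta$.

If $k+l=n$, we use the semistability of $\La/L$. The image of $L'$ in $\La/L$ has covolume at least $\min(1,|L|^{-1})$ and at most $|L'|/|A|$. Since $H_l=H_k\ge1$ and $H_i\ge1$, we get
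\[
\delta^{1/n}\le|A|\le H_k^2M^{2/n}.
\]
By \eqref{eq:H}, $\frac1n\log V(A)$ is confined to an interval of length $O(k\log n)$. So we can choose $\mathcal I$ with $U\ll k^2\log n$.

In both cases $U\ll k^2/\delta$. As $\alpha(i,k)\ll e^{-2k}$, summation over $i$ gives (1).
\end{proof}

For $k\le n/2$ and a Borel function $\psi:X_k\to[0,1]$, define the truncated count
\[
N_\psi(M):=\sum_{\substack{L\in\Gr_k(\La)\text{ admissible}\\ V(L)\le M}}\psi([L]),\qquad\text{and put}\qquad \langle\psi\rangle:=\int_{X_k^{\sst}}\psi\,d\mu_k.
\]

\begin{prop}\label{prop:var}
Let $k\le n/2$ and $1\le M\le n^2$. If $2k=n$, assume that $\psi$ is constant. Then, uniformly as $n\to\infty$,
\[
\E N_\psi(M)=\big(\langle\psi\rangle+o(1)\big)M,\qquad \operatorname{Var}N_\psi(M)\ll M+\delta\,2^{-k/2}M^2.
\]
\end{prop}

\begin{proof}
The first claim follows from \eqref{eq:unfold} and Lemma \ref{lem:adm}(2). Call the mean $\bar N$, and expand $N_\psi(M)^2$ as a sum over pairs $(L,L')$. The diagonal contributes at most $M$ to its mean. Distinct pairs with $L\cap L'\ne0$ contribute $O(\delta e^{-k}M^2)$ by Lemma \ref{lem:overlap}. For the remaining pairs we apply \eqref{eq:unfold} to $L$ and drop the semistability conditions on $\La/L$ and $\La/L'$.

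If $2k<n$, Lemma \ref{lem:transv} bounds their contribution by $(\bar N/\theta_{n-k})^2=\bar N^2+O(e^{-n}M^2)$.

If $2k=n$, we may take $\psi=1$. Lemma \ref{lem:compl}(2) bounds the contribution by $(1+O(2^{-k}))M^2$. By Lemma \ref{lem:adm}(1) we have $\bar N\ge M-1-O(e^{-k}M)$. So the contribution is at most $\bar N^2+O(M+2^{-k}M^2)$, and here $2^{-k}\ll\delta\,2^{-k/2}$.
\end{proof}

\begin{prop}\label{prop:pairs}
Fix $M\ge1$. Uniformly in $0<k,l<n$, with probability $1-o(1)$, no two distinct sublattices $L\in\Gr_k(\La)$ and $L'\in\Gr_l(\La)$ with $V(L),V(L')\le M$ are correlated.
\end{prop}

\begin{proof}
By duality and symmetry we may assume $k\le l\le n-k$. By Lemma \ref{lem:adm}(3) it suffices to count pairs with $L$ admissible. The mean number of those with $L\cap L'\ne0$ is $O(\delta M^2)$ by Lemma \ref{lem:overlap}. The mean number of correlated pairs with $L\cap L'=0$ is $O(M^2/n)$. This follows from \eqref{eq:unfold} with Lemmas \ref{lem:transv} and \ref{lem:angle} if $k+l<n$, and with Lemma \ref{lem:compl}(1) if $k+l=n$.
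\end{proof}

\section{The limit law}\label{sec:limit}

\subsection{The Laplace functional}
Let $k_1,\dots,k_r$ be as in Theorem \ref{thm:main}, and put $\mathcal G(\La)=\bigcup_j\Gr_{k_j}(\La)$. We treat two situations together.
\begin{enumerate}
\item[(a)] The functions $f_1,\dots,f_r$ depend on a variable $x\in(0,\infty)$ only.
\item[(b)] We have $r=1$, the rank $k_1$ is fixed, and $f_1$ is a function on $(0,\infty)\times X_{k_1}$.
\end{enumerate}
In both cases the $f_j$ are non-negative, Lipschitz, compactly supported and independent of $n$. In case (a) we regard $f_j(x,\cdot)$ as a constant function of the shape. For $L\in\Gr_{k_j}(\La)$ put $f(L)=f_j(V(L),[L])$, and let
\[
S:=\sum_{L\in\mathcal G(\La)}f(L),\qquad S_L:=S-f(L),\qquad\Phi(t):=\E\,e^{-tS}.
\]

\begin{prop}\label{prop:mecke}
For each $j$ and each fixed $t\in(0,1]$, as $n\to\infty$,
\[
\E\sum_{L\in\Gr_{k_j}(\La)}f(L)\,e^{-tS}=\Phi(t)\int_0^\infty\!\!\int_{X^{\sst}_{\bar k_j}}f_j\,e^{-tf_j}\,d\mu_{\bar k_j}\,dx+o(1).
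\]
\end{prop}

\begin{proof}
Using duality in case (a), we may assume that $k:=k_j\le n/2$. Fix $M\ge2$ so large that all the $f_i$ vanish for $x\notin[1/M,M]$. In this proof $o(1)$ refers to $n\to\infty$ with $M$ fixed. Constants in $O(\cdot)$ may depend on $t$ and the $f_i$, but not on $M$ unless indicated. Put
\[
\psi_x:=f_j(x,\cdot)\,e^{-tf_j(x,\cdot)},\qquad
\Psi_x(y):=\E_{k,y}\big[\one_{X_k^{\sst}}([L])\,\psi_x([L])\,e^{-tS_L}\big].
\]
These functions are bounded, and they vanish for $x$ outside a fixed compact set.

\emph{Step 1: truncation.} The sum in the proposition is at most $Se^{-tS}\le1/t$. By Lemma \ref{lem:adm}(3), restricting it to admissible $L$ changes its mean by $o(1)$. By \eqref{eq:unfold} and Lemma \ref{lem:adm}(2), the left side of the proposition is therefore
\begin{equation}\label{eq:step1}
\int_0^\infty\Psi_x(x)\,dx+o(1).
\end{equation}

\emph{Step 2: invariance.} Let $\mathcal B$ be the set of lattices $\La$ for which $\{L'\in\mathcal G(\La)\mid V(L')\le M\}$ has more than $n^{1/8}$ elements, or contains two distinct correlated elements. By \eqref{eq:thunder} and Proposition \ref{prop:pairs}, $\PP(\mathcal B)=o(1)$. Put
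\[
\epsilon(y):=\PP_{k,y}(L\text{ is semistable and }\La\in\mathcal B).
\]
By \eqref{eq:unfold}, Lemma \ref{lem:adm}(2), the Cauchy--Schwarz inequality and Proposition \ref{prop:var},
\[
\int_0^M\epsilon(y)\,dy=\E\big[N_1(M)\one_{\mathcal B}\big]+o(1)=o(1).
\]

Let $x,y\in[1/M,M]$ and $s=\log(y/x)$. If $(\La,L)$ has law $\PP_{k,x}$, then $(a_s\La,a_sL)$ has law $\PP_{k,y}$, and $[a_sL]=[L]$. Suppose that neither $\La$ nor $a_s\La$ lies in $\mathcal B$. Then at most $2n^{1/8}$ sublattices $L'\ne L$ satisfy $f(L')\ne0$ or $f(a_sL')\ne0$. In the first case $L'$ is not correlated with $L$. In the second case $a_sL'$ is not correlated with $a_sL$. Lemma \ref{lem:geod}, applied to $a_s$ or to $a_{-s}$, gives $f(a_sL')-f(L')=O_M(n^{-1/4})$. So $S_L$ changes by $O_M(n^{-1/8})$, and
\[
|\Psi_x(x)-\Psi_x(y)|\le O\big(\epsilon(x)+\epsilon(y)\big)+O_M(n^{-1/8}).
\]
Averaging over $y$, we see that \eqref{eq:step1} equals
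\begin{equation}\label{eq:step2}
\int_0^\infty\Big(\frac1M\int_0^M\Psi_x(y)\,dy\Big)dx+O(1/M)+o(1).
\end{equation}

\emph{Step 3: averaging.} Apply Lemma \ref{lem:adm}(2) and \eqref{eq:unfold} to turn the inner integral back into a sum over admissible $L$. We have $S_L=S$ unless $f(L)\ne0$, and the mean number of such $L$ is $O(1)$. Hence, uniformly in $x$,
\[
\frac1M\int_0^M\Psi_x(y)\,dy=\E\Big[\frac{N_{\psi_x}(M)}{M}\,e^{-tS}\Big]+O(1/M)+o(1).
\]
By Proposition \ref{prop:var}, the $L^2$-distance from $N_{\psi_x}(M)/M$ to the constant $\langle\psi_x\rangle$ is $O(M^{-1/2})+o(1)$. So \eqref{eq:step2} equals
\[
\Phi(t)\int_0^\infty\langle\psi_x\rangle\,dx+O(M^{-1/2})+o(1).
\]
Let $n\to\infty$ and then $M\to\infty$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:shape}}
Let $\lambda(t)$ be the sum over $j$ of the double integrals in Proposition \ref{prop:mecke}. The proposition says that $\Phi'(t)+\lambda(t)\Phi(t)\to0$ for each $t\in(0,1]$. Both $\lambda$ and $\Phi'$ are bounded uniformly in $n$, since $|\Phi'|\le\E S=O(1)$ by \eqref{eq:thunder}. Multiply by $\exp\int_0^t\lambda$ and integrate over $[0,1]$. Dominated convergence gives
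\[
\E\,e^{-S}=\exp\Big(-\sum_{j=1}^r\int_0^\infty\!\!\int_{X^{\sst}_{\bar k_j}}\big(1-e^{-f_j}\big)\,d\mu_{\bar k_j}\,dx\Big)+o(1).
\]
The main term is the Laplace functional of independent Poisson processes.

It suffices to prove the theorems along subsequences on which each $\theta_{\bar k_j}$ converges. The limits are positive by Lemma \ref{lem:theta}. By uniform approximation and \eqref{eq:thunder}, the last formula extends to all non-negative continuous $f_j$ of compact support. Convergence of these Laplace functionals is equivalent to convergence in law for the vague topology (\cite{kallenberg}, Theorem 4.11).

No points escape to $0$, because the mean number of points in $[0,x]$ is $x$. This gives convergence on $[0,\infty)$, and hence convergence in law of the smallest point. The ranks were arbitrary and the limit law is continuous, so the convergence is uniform as stated in Theorem \ref{thm:main}.

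In case (b) no points escape to infinity in $X_k$ either. Indeed, by \eqref{eq:fixed} and Mahler's criterion, the admissible $L$ with $V(L)\le M$ have their shapes in a fixed compact set, and Lemma \ref{lem:adm}(3) applies. This gives the last assertion of Theorem \ref{thm:shape}. \qed

\subsection{Proof of Theorem \ref{thm:all}}
By duality it suffices to treat the ranks $k\le n/2$. By \eqref{eq:thunder}, $\PP(c_{n,k}d_k^n<n^{-2})\le n^{-2}$. By Proposition \ref{prop:var} and Lemma \ref{lem:theta}, $\E N_1(n^2)\gg n^2$. So Chebyshev's inequality gives
\[
\PP\big(c_{n,k}d_k^n>n^2\big)\le\PP\big(N_1(n^2)=0\big)\ll n^{-2}+\delta\,2^{-k/2}.
\]
The sum of these bounds over $k$ is $O(\delta)$. \qed

\section{Rankin's constant}\label{sec:rankin}

We prove Theorem \ref{thm:rankin}. Following Klartag \cite{klartag}, we deform a lattice at random, and forbid each direction of deformation that would affect, to first order, a sublattice that has become too dense. We renormalize the Euclidean structure after each step, so that the computation takes place at the identity matrix.

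By duality we assume $k\le n/2$. Put $K=n(n-k)$, fix $0<x_0<\min(1,K/4)$, and define $T>0$ by $4x_0e^{T/2}=K$.

\subsection{The initial lattice}
Let $B_t$ be a standard Brownian motion and $p_t(u)=\PP(|B_t|\ge u)$. For $u>0$ this is the probability that $B$ reaches $-u$ by time $t$. Put $u_L=\log(V(L)/x_0)$. By \eqref{eq:thunder},
\[
\E\sum_{L\in\Gr_k(\La)}\int_0^Tp_t(u_L)\,dt=x_0\int_0^T\E\,e^{|B_t|}\,dt\le2x_0\int_0^Te^{t/2}\,dt\le K.
\]
By \eqref{eq:thunder} again, $\sum_Le^{-2u_L}$ is almost surely finite, and all $u_L$ are positive with probability at least $1-x_0$. So there is a lattice $\La_0$ of covolume $1$ with
\begin{equation}\label{eq:start}
u_L>0\ \text{ for all }L,\qquad\sum_Le^{-2u_L}<\infty,\qquad\sum_L\int_0^Tp_t(u_L)\,dt\le\frac K{1-x_0}.
\end{equation}
From now on $u_L$ refers to $\La_0$, and implied constants may depend on $n$, $x_0$ and $\La_0$.

\subsection{The random walk}
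We give the space of symmetric matrices the Hilbert--Schmidt scalar product. For a small symmetric matrix $X$ put $g_X=\det(1+X)^{-1/(2n)}(1+X)^{1/2}$. Uniformly in $L$,
\begin{align}
\log V(g_XL)-\log V(L)&=\tfrac n2\log\det(1+P_LXP_L)-\tfrac k2\log\det(1+X)\notag\\
&=\langle e_L,X\rangle+q_L(X)+O(\|X\|^3),\label{eq:taylor}
\end{align}
where
\[
e_L=\tfrac12(nP_L-k),\qquad q_L(X)=\tfrac k4\|X\|^2-\tfrac n4\|P_LXP_L\|^2.
\]
The number $\sigma^2:=\|e_L\|^2=kK/4$ does not depend on $L$.

Let $R$ be a large integer and $\varepsilon=T/R$. For $0\le i<R$ we define $\La_{i+1}=g_{X_i}\La_i$, and we identify the sets $\Gr_k(\La_i)$ with each other. Write $e_{L,i}$ and $q_{L,i}$ for the above quantities in $\La_i$, and put
\[
m_L(i)=\sum_{j<i}\langle e_{L,j},X_j\rangle,\qquad F_i=\{L\mid u_L+m_L(i)\le0\}.
\]
To define $X_i$, choose an orthonormal basis of the orthogonal complement of $\{e_{L,i}\mid L\in F_i\}$. This space contains the identity matrix, and its dimension $d$ is at least $n(n+1)/2-\#F_i$. Let $X_i$ be $\sqrt{\varepsilon d}/\sigma$ times a uniformly chosen basis vector with a uniformly chosen sign. Since $\|X_i\|=O(\sqrt\varepsilon)$, each $F_i$ is finite.

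Write $\E_i$ for the expectation given the first $i$ steps. For every symmetric matrix $Y$ we have $\E_i\langle Y,X_i\rangle^2\le\varepsilon\|Y\|^2/\sigma^2$. Thus $m_L$ is a martingale whose increments are $O(\sqrt\varepsilon)$ and have conditional variance at most $\varepsilon$. It stays constant once $L$ has entered $F_i$, so
\begin{equation}\label{eq:linear}
u_L+m_L(R)\ge-O(\sqrt\varepsilon).
\end{equation}
Moreover $\E_i\|P_LX_iP_L\|^2\le\frac12k(k+1)\varepsilon/\sigma^2$. Hence for every $L$
\begin{equation}\label{eq:drift}
\E_i\,q_{L,i}(X_i)\ge\frac{\varepsilon}{\sigma^2}\Big(\frac k4\Big(\frac{n(n+1)}2-\#F_i\Big)-\frac{nk(k+1)}8\Big)=\varepsilon\Big(\frac12-\frac{\#F_i}K\Big).
\end{equation}

\begin{lem}\label{lem:frozen}
Let $Z=\frac\varepsilon K\sum_{i<R}\#F_i$. Then $\limsup_{\varepsilon\to0}\E Z\le1/(1-x_0)$.
\end{lem}

\begin{proof}
Fix $L$. By Skorokhod's embedding (\cite{hallHeyde}, Theorem A.1), $m_L$ has the law of $(B_{\tau_i})_i$ for an increasing sequence of random times. Their increments have conditional mean at most $\varepsilon$ and second moment $O(\varepsilon^2)$. So $\tau_{\lfloor t/\varepsilon\rfloor}\le t+o(1)$ in probability, and
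\[
\limsup_{\varepsilon\to0}\PP\big(L\in F_{\lfloor t/\varepsilon\rfloor}\big)\le p_t(u_L).
\]
Also $\PP(L\in F_i)\le e^{-2u_L}\,\E\,e^{-2m_L(i)}\ll e^{-2u_L}$, because $m_L$ has at most $T/\varepsilon$ increments, each centred and of size $O(\sqrt\varepsilon)$. The claim follows from \eqref{eq:start} and the reverse Fatou lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rankin}}
Fix $\kappa>0$. Over the whole walk each $\log V(L)$ changes by $O(\varepsilon^{-1/2})$. So there is a constant $C$ such that, for small $\varepsilon$, every $L$ with $u_L>C\varepsilon^{-1/2}$ ends with $V(L)\ge K/4$. By \eqref{eq:start} the other $L$ number at most $\exp O(\varepsilon^{-1/2})$.

For each of these, $\sum_i\big(q_{L,i}(X_i)-\E_iq_{L,i}(X_i)\big)$ is a sum of $T/\varepsilon$ martingale increments of size $O(\varepsilon)$. By Azuma's inequality it is less than $-\kappa$ with probability at most $\exp(-c_1\kappa^2/\varepsilon)$, where $c_1>0$ does not depend on $L$ or $\varepsilon$. We take a union bound and combine \eqref{eq:taylor}, \eqref{eq:linear} and \eqref{eq:drift}. With probability tending to $1$ as $\varepsilon\to0$,
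\[
\min_{L\in\Gr_k(\La_R)}\log V(L)\ge\log x_0+\frac T2-Z-2\kappa=\log\frac K4-Z-2\kappa.
\]
Since $Z\ge0$, Lemma \ref{lem:frozen} shows that for small $\varepsilon$ some such outcome has $Z\le1/(1-x_0)+\kappa$. Therefore
\[
\log\big(c_{n,k}\gamma_{n,k}^{n/2}\big)\ge\log\frac K4-\frac1{1-x_0}-3\kappa.
\]
Letting $\kappa\to0$ and $x_0\to0$ completes the proof. \qed

\end{document}
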